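\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\PV}{\mathrm{PV}\!}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title[Free boundaries for the fractional $p$-Laplacian]{Regularity in one-phase free boundary problems for the fractional $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that flat free boundaries in the Bernoulli problem for the fractional $p$-Laplacian are $C^{1,\alpha}$, for all $0<s<1$ and $1<p<\infty$, and that minimizers in the plane have no singular points. The flatness theorem also applies to Alt--Phillips potentials $u^\gamma$. For the fractional Laplacian it covers the whole range $0<\gamma<1$.
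\end{abstract}
\maketitle

\section{Introduction}

This paper establishes the regularity of flat free boundaries for one-phase problems whose operator is both nonlocal and nonlinear. Fix $n\ge2$, $0<s<1$, $1<p<\infty$, $0\le\gamma<1$, and let
$$\Phi(t)=|t|^{p-2}t,\qquad K(z)=|z|^{-n-sp},\qquad W(t)=t^\gamma\mathbf 1_{\{t>0\}}.$$
The fractional $p$-Laplacian is
$$Lu(x)=\PV\int_{\R^n}\Phi(u(x)-u(y))K(x-y)\,dy.$$
A \emph{minimizer} in a bounded open set $\Omega$ is a function $u\ge0$ on $\R^n$, with $u\in L^p(\Omega)$, whose energy
$$J(u)=\frac1{2p}\iint_{\R^{2n}\setminus(\Omega^c)^2}|u(x)-u(y)|^pK(x-y)\,dx\,dy+\int_\Omega W(u)\,dx$$
is finite and is least among functions that agree with $u$ outside $\Omega$. The case $\gamma=0$ is the Bernoulli problem, and $\gamma>0$ is the Alt--Phillips problem. The model solution is $U(x_n)$, where
$$U(t)=A\,t_+^\beta,\qquad \beta=\frac{sp}{p-\gamma},$$
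and the constant $A>0$ is given in Lemma \ref{ham}. With $U^{-1}:[0,\infty)\to[0,\infty)$, the associated free boundary problem is
\begin{equation}\label{FB}
\begin{cases}
Lu+W'(u)=0&\text{in }\Omega^+(u):=\Omega\cap\{u>0\},\\
|\nabla U^{-1}(u)|=1&\text{on }F(u):=\Omega\cap\p\Omega^+(u).
\end{cases}
\end{equation}
We put $\kappa=\beta\gamma$ and assume that
\begin{equation}\label{range}
\gamma=0,\qquad\text{or}\qquad p\le2,\qquad\text{or}\qquad p(1-s)+\min\{\kappa,1\}\le2.
\end{equation}
Thus there is no restriction in the Bernoulli problem, and every $\gamma$ is allowed if $p\le2$ or $sp\ge p-1$. Constants depending only on $n,s,p,\gamma$ are called universal. Viscosity solutions are defined in Section 2.

\begin{thm}\label{main}
Assume \eqref{range}. There are universal $\bar\eps,\alpha>0$ with the following property. If $u$ is a viscosity solution of \eqref{FB} in $B_1$ and
\begin{equation}\label{flat}
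U(x_n-\bar\eps)\le u(x)\le U(x_n+\bar\eps)\quad\text{in }B_1,
\end{equation}
then $F(u)\cap B_{1/2}$ is a $C^{1,\alpha}$ graph in the direction $e_n$, with universal bounds.
\end{thm}

No closeness to $U$ is required outside $B_1$. Call $x_0\in F(u)$ \emph{regular} if $r^{-\beta}u(x_0+rx)\to U(x\cdot\nu)$ locally uniformly, for some unit vector $\nu$ and some sequence $r\to0$. For minimizers we obtain the following.

\begin{thm}\label{mini}
Assume \eqref{range} and let $u$ be a minimizer in $\Omega$.
\begin{enumerate}
\item[(a)] $u$ is a viscosity solution of \eqref{FB}, and $F(u)$ is a $C^{1,\alpha}$ hypersurface near each regular point.
\item[(b)] Let $\gamma=0$. Then $u\in C^s_{\rm loc}(\Omega)$, and the regular points form an open dense subset of $F(u)$. They include all points with a tangent ball from either side, and all points where $\Omega^+(u)$ has a measure-theoretic normal.
\item[(c)] Let $\gamma=0$ and $n=2$. Then every point of $F(u)$ is regular.
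\end{enumerate}
\end{thm}

The local problems were studied by Alt and Caffarelli \cite{AC}, by Alt and Phillips \cite{AP} and, for the $p$-Laplacian, by Danielli and Petrosyan \cite{DP}. The nonlocal theory is well developed when $p=2$ and $\gamma=0$, and in that case our theorems are known. The problem was introduced in \cite{CRSi}. Flat free boundaries were treated by De Silva and Roquejoffre \cite{DR} for $s=1/2$ and by De Silva, Savin and Sire \cite{DSS} for all $s$. For the planar result see \cite{DS,EKPSS}. Ros-Oton and Weidner \cite{RW} extended these results to general linear stable operators, without using an extension.

Much less was known in the other cases. For $p\ne2$ and $\gamma=0$, the closest work is that of Costa and Marcon \cite{CM}. For $p\ge2$ they prove existence, H\"older continuity and optimal growth of minimizers. To our knowledge there was no regularity result for the free boundary for any $p\neq2$. For $p=2$ and $\gamma>0$, Yang \cite{Y} proved optimal regularity and nondegeneracy. Wu \cite{Wu} addressed flat free boundaries, in the extension formulation, only for $\gamma$ close to $0$.

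Two questions are left open. We do not treat $\gamma>0$ outside the range \eqref{range}, which is used only in Lemma \ref{zeros}. We also do not prove analogues of (b) and (c) for $\gamma>0$.

Our starting point is the idea of \cite{DR}, which builds on \cite{S,D}. A flat solution is read as a domain variation of $U$ in the direction $e_n$, and the normalized variations converge to a solution of a weighted Neumann problem. This idea does not need an extension or a linear operator. Since translates of $U$ are solutions, the singular potential disappears from the limit problem. That problem is formally associated with the energy
$$\iint\Phi'(U(x_n)-U(y_n))\,U'(x_n)U'(y_n)\,|\varphi(x)-\varphi(y)|^2K(x-y)\,dx\,dy,$$
which takes the place of $\int U_n^2|\nabla\varphi|^2$ in \cite{DR}.

The new difficulty is that the linearized operator has order $2-p(1-s)$, which can be zero or negative. We therefore do not seek the Harnack inequality that gives compactness in \cite{DR}. We keep both half-relaxed limits \cite{BP} of the domain variations, together with their weak limit, which is all that the far part of the operator sees. A Liouville theorem then shows that the three limits are one affine function.

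Sections 2 and 3 contain the definitions and the facts we need about $U$. Domain variations are introduced in Section 4 and the linearized problem in Section 5. Theorem \ref{main} is proved in Section 6, using the Liouville theorem proved in Section 7. Section 8 deals with minimizers. The Appendix locates the zeros of a Mellin symbol.

\section{Definitions and basic lemmas}

We write $x=(x',x_n)$ and $H=\{x_n>0\}$, and we set
$$\mu=\beta-\kappa=sp-\beta(p-1)\in(0,s],\qquad\theta=\min\{1-\mu,\ p(1-s)\}>0,$$
$$\|u\|_*=\int_{\R^n}|u(y)|^{p-1}(1+|y|)^{-n-sp}\,dy.$$
The exponent $\alpha\in(0,\mu/2)$ will be fixed in Lemma \ref{zeros}. Throughout, $\chi$ is a smooth, radially nonincreasing cutoff, equal to $1$ in $B_{1/2}$ and supported in $B_1$.

\begin{defn}
Let $u\ge0$ be continuous in $\Omega$ and let $x\in\Omega^+(u)\cup F(u)$. Let $h$ be $C^2$ near $x$, with $h(x)=U^{-1}(u(x))$ and $\nabla h(x)\ne0$. Then $U(h)$ \emph{touches $u$ from below} at $x$ if $U(h)\le u$ near $x$, and \emph{from above} if $U(h)\ge u$ near $x$.
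\end{defn}

\begin{defn}\label{visc}
A function $u\ge0$ on $\R^n$, continuous in $\Omega$ and with $\|u\|_*<\infty$, is a \emph{viscosity solution} of \eqref{FB} if the following holds. Whenever $U(h)$ touches $u$ from below at $x$,
$$Lu(x)+W'(u(x))\ge0\ \text{ if }u(x)>0,\qquad|\nabla h(x)|\le1\ \text{ if }x\in F(u).$$
Whenever $U(h)$ touches $u$ from above, the opposite inequalities hold.
\end{defn}

By Lemma \ref{split} below, $Lu(x)$ exists in $[-\infty,\infty]$ at such points of $\Omega^+(u)$. Solutions and minimizers are preserved by the rescaling $r^{-\beta}u(rx)$.

For $a\ge0$ let $w(a,t)=\Phi'(U(a)-U(t))U'(t)$ if $t>0$, and $w(a,t)=0$ if $t\le0$. Then $w\ge0$ and
\begin{equation}\label{w}
\Phi(U(a)-U(t_1))-\Phi(U(a)-U(t_2))=\int_{t_1}^{t_2}w(a,t)\,dt.
\end{equation}
By Scheff\'e's lemma, $a\mapsto w(a,\cdot)$ is continuous from $[0,\infty)$ to $L^1_{\rm loc}(\R)$. Since $U$ is locally H\"older with exponent $\min\{\beta,1\}$, for $0\le a\le M$ we have
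\begin{equation}\label{wbound}
\int_{|t-a|<\rho}w(a,t)\,dt\le
\begin{cases}C(M)\rho^{sp-1+\theta},&\rho\le1,\\ C(M)\rho^{sp-\mu},&\rho\ge1.\end{cases}
\end{equation}

\begin{lem}\label{near}
Let $\ell$ be affine, with $a=\ell(x)\in[0,M]$ and $1/M\le|\nabla\ell|\le M$. For measurable $h$ put
$$I(E)=\int_E\big|\Phi(U(a)-U(h(y)))-\Phi(U(a)-U(\ell(y)))\big|K(x-y)\,dy.$$
\begin{enumerate}
\item[(a)] If $r\le1$ and $|h-\ell|\le\eta|y-x|^2\le M|y-x|$ in $B_r(x)$, then $I(B_r(x))\le C(M)\eta r^\theta$.
\item[(b)] If $R\ge1$, $E\cap B_R(x)=\emptyset$ and $|h-\ell|\le\eta|y-x|^{1+\alpha}\le M|y-x|$ in $E$, then $I(E)\le C(M)\eta R^{\alpha-\mu}$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $|h-\ell|\le d\le C\rho$ on a subset of $B_\rho(x)\setminus B_{\rho/2}(x)$. By \eqref{w}, this subset contributes at most
$$C\rho^{-n-sp}\int_{-d}^d\int_{B_\rho(x)}w(a,\ell(y)+\tau)\,dy\,d\tau\le Cd\,\rho^{-1-sp}\int_{|t-a|\le C\rho}w(a,t)\,dt.$$
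Use \eqref{wbound} and sum over dyadic $\rho$.
\end{proof}

\section{Properties of $U$}

Let $L^\rho$ be the operator $L$ with the integral restricted to $|y-x|>\rho$. Functions of one variable are identified with functions of $x_n$. On them $L^\rho$ has the kernel
$$K_1^\rho(\tau)=\int_{|z'|^2+\tau^2>\rho^2}K(z',\tau)\,dz',$$
which increases to $K_1(\tau)=c|\tau|^{-1-sp}$ as $\rho\downarrow0$.

The next identity contains both the equation for $U$ and the free boundary condition. For $\gamma=0$, the equation $LU=0$ is due to \cite{IMS}.

\begin{lem}\label{ham}
There is a unique $A>0$ such that, for all $R\ge0$,
\begin{equation}\label{hamid}
0\le-\int_0^RL^\rho U(a)\,U'(a)\,da\ \uparrow\ W(U(R))\qquad\text{as }\rho\downarrow0.
\end{equation}
With this value of $A$, we have $LU+W'(U)=0$ in $(0,\infty)$.
\end{lem}
\begin{proof}
For $\tau>0$ let $D(a)=U(a+\tau)-U(a)$. A shift of variable gives
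\begin{align*}
Q(R,\tau)&:=\int_{-\infty}^R\big[\Phi(D(a))-\Phi(D(a-\tau))\big]U'(a)\,da\\
&=\int_{R-\tau}^R\Phi(D(a))U'(a)\,da-\frac{D(R-\tau)^p}p\\
&=\int_{R-\tau}^R\big[\Phi(U(a+\tau)-U(a))-\Phi(U(R)-U(a))\big]U'(a)\,da.
\end{align*}
This is positive for $R>0$. The middle term of \eqref{hamid} equals $\int_0^\infty Q(R,\tau)K_1^\rho(\tau)\,d\tau$. Now $Q(R,\tau)=R^{\beta p}Q(1,\tau/R)$, and $Q(1,\tau)$ is $O(\tau^p)$ at $0$ and $O(\tau^{\beta(p-1)})$ at infinity. So for $R>0$ the integral increases to $c_*A^pR^\kappa$, with $c_*\in(0,\infty)$ universal. Take $A=c_*^{-1/(p-\gamma)}$.

Finally, $\Phi(D(a))-\Phi(D(a-\tau))=O(\tau^p)$ locally uniformly in $a>0$. Hence $L^\rho U\to LU$ locally uniformly there, and we may differentiate the limit identity in $R$.
\end{proof}

For affine $\ell$ with $\ell(x)\ge0$, define
$$\cR_r[u,\ell](x)=\int_{|y-x|>r}\Big[\Phi\big(U(\ell(x))-u(y)\big)-\Phi\big(U(\ell(x))-U(\ell(y))\big)\Big]K(x-y)\,dy.$$
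This is nonincreasing in $u$. For fixed $r>0$ it is jointly continuous in $x$, $\ell$ and $u$, with convergence of $u$ measured by $\|\cdot\|_*$. If $q=|\nabla\ell|>0$, $a=\ell(x)>0$ and $u(x)=U(a)$, then rotation and scaling give
\begin{equation}\label{dec}
L^\rho u(x)=q^{sp}L^{q\rho}U(a)+\cR_\rho[u,\ell](x).
\end{equation}
If instead $\ell(x)=0$, then for $\lambda>0$ and $r<r_0\le\infty$ homogeneity gives
\begin{equation}\label{gain}
\int_{r<|y-x|<r_0}\big[U(\lambda\ell)^{p-1}-U(\ell)^{p-1}\big]K(x-y)\,dy=c(q)\,(\lambda^{\beta(p-1)}-1)(r^{-\mu}-r_0^{-\mu}),
\end{equation}
with $c(q)>0$.

\begin{lem}\label{split}
Let $h,\ell,r,\eta$ be as in Lemma \ref{near}(a), with $a>0$ and $q=|\nabla\ell|$. Suppose that $\|u\|_*<\infty$, $u(x)=U(a)$ and $u\ge U(h)$ in $B_r(x)$. Then $Lu(x)\in[-\infty,\infty)$ exists, and
\begin{equation}\label{key}
Lu(x)+W'(u(x))\le(1-q^{sp})W'(u(x))+\cR_r[u,\ell](x)+C\eta r^\theta.
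\end{equation}
The right side tends to the left side as $r\to0$. If $u\le U(h)$ in $B_r(x)$, the symmetric statements hold, with $\ge$ and $-C\eta r^\theta$ in \eqref{key}.
\end{lem}
\begin{proof}
By Lemma \ref{near}(a), the integrand of $\cR_\rho$ is bounded above in $B_r(x)$ by a function of $L^1$ norm at most $C\eta r^\theta$. Let $\rho\to0$ in \eqref{dec} and use Lemma \ref{ham}.
\end{proof}

\section{The function $\tilde u$}

Let $k\to\infty$ along a sequence and put $\eps_k=2^{-k\alpha}$. Suppose that $u_k\ge0$ is continuous in $B_{2^k}$ and satisfies there
\begin{equation}\label{trap}
U\big(x_n-C\eps_k(1+|x|)^{1+\alpha}\big)\le u_k(x)\le U\big(x_n+C\eps_k(1+|x|)^{1+\alpha}\big).
\end{equation}
Let $D_k$ be the closure of $\{u_k>0\}$ in $B_{2^k}$. The \emph{domain variation} of $u_k$ is
$$\tilde u_k=\frac{U^{-1}(u_k)-x_n}{\eps_k}\ \text{ in }D_k,\qquad\tilde u_k=-\frac{(x_n)_+}{\eps_k}\ \text{ in }B_{2^k}\setminus D_k.$$
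It is continuous on $D_k$, and throughout $B_{2^k}$ we have
$$u_k=U(x_n+\eps_k\tilde u_k),\qquad|\tilde u_k|\le C(1+|x|)^{1+\alpha}.$$
In \cite{DR} it is the argument of the solution that is displaced. Displacing the argument of $U$ gives a single-valued function.

Pass to a subsequence along which $\tilde u_k\rightharpoonup g$ weakly-$*$ in $L^\infty_{\rm loc}$. For $x\in\overline H$ define
$$f^+(x)=\limsup_{k\to\infty,\ D_k\ni y\to x}\tilde u_k(y),\qquad f^-(x)=\liminf_{k\to\infty,\ D_k\ni y\to x}\tilde u_k(y).$$
Then $f^+$ and $-f^-$ are upper semicontinuous and $f^-\le f^+$. By Fatou's lemma, $f^-\le g\le f^+$ a.e.\ in $H$.

\begin{lem}\label{order}
Let $u\ge0$ be continuous on a closed cylinder $Z$ with axis $e_n$, and positive on its top face. Let $h$ be continuous and nondecreasing in $x_n$. If $h\le U^{-1}(u)$ in $Z\cap\{u>0\}$, then $U(h)\le u$ in $Z$. The same holds with both inequalities reversed.
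\end{lem}
\begin{proof}
Let $u(y)=0$ and let $\bar y$ be the highest zero of $u$ on the vertical segment through $y$. By continuity $h(\bar y)\le0$, so $h(y)\le0$. The reversed statement is immediate.
\end{proof}

\begin{lem}\label{touch}
Let $\psi\in C^2$ touch $f^+$ strictly from above at $x_0\in\overline H$. Along a subsequence there are $c_k\to0$ and $D_k\ni x_k\to x_0$ such that $U(x_n+\eps_k(\psi+c_k))$ touches $u_k$ from above at $x_k$, in a neighborhood of $x_0$ independent of $k$. The same holds for $f^-$ from below.
\end{lem}
\begin{proof}
Let $Z$ be a small cylinder centered at $x_0$. Let $c_k$ be the maximum of $\tilde u_k-\psi$ on $Z\cap D_k$, attained at $x_k$. Along a subsequence realizing $f^+(x_0)$, strictness forces $x_k\to x_0$ and $c_k\to0$. Now apply Lemma \ref{order}. For $f^-$ use the minimum.
\end{proof}

\section{The linearized problem}

The linearized operator is
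$$\cL\varphi(x)=\PV\int_H(\varphi(y)-\varphi(x))N(x,y)\,dy,\qquad N(x,y)=w(x_n,y_n)K(x-y).$$
The kernel $N$ is invariant under translations in $x'$ and is homogeneous of degree $-n-1-\mu$. On functions of $x_n$ it reduces to $N_1(a,t)=w(a,t)K_1(t-a)$.

\begin{lem}\label{ker}
Let $0\le x_n\le M$ and $\delta\le1\le R$. The constants below depend on $M$.
\begin{enumerate}
\item[(a)] We have $\int_{|y-x|>1}N\,dy\ge c>0$ and
$$\int_{B_\delta(x)}|y-x|^2N\,dy\le C\delta^\theta,\qquad\int_{|y-x|>R}|y-x|^{1+\alpha}N\,dy\le CR^{\alpha-\mu}.$$
\item[(b)] If $x_n>0$ and $0<r\le\infty$, then $\PV\int_{B_r(x)}(y-x)N\,dy=b_r(x_n)e_n$, where
$$x_n|b_\delta(x_n)|\le C\delta^\theta,\qquad b_\infty=sp\,W'(U).$$
\item[(c)] If $-\beta<\operatorname{Re}\lambda<1+\mu$, then $\cL x_n^\lambda=m(\lambda)x_n^{\lambda-1-\mu}$ in $H$. Here, for some $c>0$,
$$m(\lambda)=c\int_0^\infty\big[\cosh((2\lambda-1+\kappa)\xi)-\cosh((1-\kappa)\xi)\big]\frac{(\sinh\beta\xi)^{p-2}}{(\sinh\xi)^{1+sp}}\,d\xi.$$
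\end{enumerate}
\end{lem}
\begin{proof}
The lower bound in (a) is clear. The upper bounds follow from \eqref{wbound} on dyadic annuli.

In (b) the tangential components vanish by symmetry. For small $\tau$ we have $\tau[w(1,1+\tau)-w(1,1-\tau)]=O(|\tau|^p)$, so $|b_r(1)|\le C\min\{r^{p-sp},1\}\le Cr^\theta$. The first claim follows from $b_\delta(a)=a^{-\mu}b_{\delta/a}(1)$ and $\theta\le1-\mu$. Since $(\tau K_1)'=-spK_1$, integration by parts and \eqref{w} give $sp\,LU=-b_\infty$. The boundary terms at $a\pm\rho$ add up to $O(\rho^{p-sp})$, and those at infinity vanish.

For (c), substitute $y_n=x_ne^{2\xi}$ and add the contributions of $\xi$ and $-\xi$.
\end{proof}

On the real axis $m''>0$, and the zeros of $m$ are $0$ and $1-\kappa$, counted with multiplicity. Hence $m(1+\alpha)>0$, and $\cL\omega=0$ for the increasing function
$$\omega(t)=t^{1-\kappa}\ \ (\kappa<1),\qquad\omega(t)=\log t\ \ (\kappa=1),\qquad\omega(t)=-t^{1-\kappa}\ \ (\kappa>1).$$
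The following lemma is proved in the Appendix.

\begin{lem}\label{zeros}
Assume \eqref{range}. There is $\alpha\in(0,\mu/2)$, with $2\alpha\ne\kappa-1$, such that in the strip $-2\alpha\le\operatorname{Re}\lambda\le1+2\alpha$ all zeros of $m$ are real, and $|m(\lambda)|\ge c>0$ for large $|\lambda|$.
\end{lem}

A boundary condition is needed only if $\kappa<1$. Accordingly, let $H^*=\overline H$ if $\kappa<1$ and $H^*=H$ otherwise.

\begin{defn}\label{sub}
Let $f$ be upper semicontinuous on $H^*$ and let $g$ be measurable, with $g\le f$ a.e.\ and $|f|+|g|\le C(1+|x|)^{1+\alpha}$. The pair $(f,g)$ is a \emph{subsolution} if the following hold.
\begin{enumerate}
\item[(i)] If a $C^2$ function touches $f$ from above at $x\in H$, then
$$\PV\int_H(g(y)-f(x))N(x,y)\,dy\ge0.$$
\item[(ii)] If $\kappa<1$, no function $\psi-\eta\,\omega(x_n)$ with $\eta>0$, $\psi\in C^2$ and $\p_n\psi(x)=0$ touches $f$ from above at $x\in\p H$.
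\end{enumerate}
A function $\varphi$ is a \emph{solution} if $(\varphi,\varphi)$ and $(-\varphi,-\varphi)$ are subsolutions.
\end{defn}

By Lemma \ref{ker}, the principal value in (i) exists in $[-\infty,\infty)$, and the inequality is equivalent to
\begin{equation}\label{far}
\int_{|y-x|>\delta}(g(y)-f(x))N(x,y)\,dy\ge-C\delta^\theta\quad\text{for all small }\delta.
\end{equation}
Here $C$ depends only on the $C^2$ norm of the test function and, locally uniformly, on $x_n>0$. In particular, (i) for continuous $f=g$ is preserved by locally uniform limits in $H$ with a common growth bound. Subsolutions are preserved by dilations, by translations in $x'$ and by multiplication by positive constants.

\begin{thm}[Liouville theorem]\label{liou}
Let $(f^+,g)$ and $(-f^-,-g)$ be subsolutions, with $f^-\le f^+$. Then $f^+=f^-=c+\xi\cdot x'$ in $H$, for some $c\in\R$ and $\xi\in\R^{n-1}$.
\end{thm}

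The proof is in Section 7.

\section{Improvement of flatness}

As in \cite{CRSa}, we control the nonlocal terms by assuming flatness at many scales.

\begin{thm}[Improvement of flatness]\label{improve}
For every $M$ there is $k_0$ with the following property. Let $u$ be a viscosity solution in $B_1$, with $0\in F(u)$ and $\|u\|_*\le M$. Let $k\ge k_0$, and suppose that for $j=0,\dots,k$ there are unit vectors $\nu_j$ such that
\begin{equation}\label{scales}
U(x\cdot\nu_j-2^{-j(1+\alpha)})\le u(x)\le U(x\cdot\nu_j+2^{-j(1+\alpha)})\quad\text{in }B_{2^{-j}}.
\end{equation}
Then \eqref{scales} also holds for $j=k+1$, with some unit vector $\nu_{k+1}$.
\end{thm}

Suppose that the theorem fails for solutions $u^{(k)}$, along a sequence $k\to\infty$. Rotate so that $\nu_k=e_n$, and put $u_k(x)=2^{k\beta}u^{(k)}(2^{-k}x)$. Comparing \eqref{scales} at consecutive scales in the positivity set gives $|\nu_j-\nu_{j+1}|\le C2^{-j\alpha}$. Hence $u_k$ satisfies \eqref{trap}. Moreover,
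\begin{equation}\label{tail}
\int_{|y|>2^k}\big(u_k^{p-1}+|y|^{\beta(p-1)}\big)K(y)\,dy\le C2^{-k\mu}=o(\eps_k).
\end{equation}
Let $f^\pm$ and $g$ be the limits from Section 4.

\begin{lem}\label{limit}
The pairs $(f^+,g)$ and $(-f^-,-g)$ are subsolutions. Moreover, for any $\kappa$, no $\psi\in C^2$ with $\p_n\psi(x_0)<0$ touches $f^+$ or $-f^-$ from above at $x_0\in\p H$.
\end{lem}
\begin{proof}
We treat $f^+$, the other case being symmetric. Let $\psi$ touch $f^+$ from above at $x_0\in\overline H$. We may assume that the contact is strict. Take $x_k,c_k$ from Lemma \ref{touch}. Let $P_k$ be the tangent affine function of $\psi+c_k$ at $x_k$, and let $P$ be that of $\psi$ at $x_0$. Put
$$\ell_k(y)=y_n+\eps_kP_k(y),\qquad a_k=\ell_k(x_k)\ge0,\qquad q_k=|\nabla\ell_k|.$$
Then $a_k\to a_0:=(x_0)_n$ and $(q_k^{sp}-1)/\eps_k\to sp\,\p_n\psi(x_0)$. We claim that, for each $\delta>0$,
\begin{equation}\label{conv}
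\eps_k^{-1}\cR_\delta[u_k,\ell_k](x_k)\to-\int_{|y-x_0|>\delta}(g-P)(y)N(x_0,y)\,dy.
\end{equation}

By \eqref{tail} and Lemma \ref{near}(b), the region $|y|>R$ contributes at most $CR^{\alpha-\mu}+o(1)$ to the left side when $R$ is large. In $B_R$, by \eqref{w}, the integrand on the left is
$$-K(x_k-y)\int_{P_k(y)}^{\tilde u_k(y)}w(a_k,y_n+\eps_k\tau)\,d\tau.$$
The limits of integration are bounded. Also $w(a_k,\cdot+\eps_k\tau)\to w(a_0,\cdot)$ in $L^1_{\rm loc}$, uniformly for bounded $\tau$. So the inner integral differs from $(\tilde u_k-P_k)(y)w(a_0,y_n)$ by $o(1)$ in $L^1(B_R)$. The weak convergence of $\tilde u_k$ now gives \eqref{conv}.

If $u_k(x_k)>0$, then Definition \ref{visc} and Lemma \ref{split} give, for small $\delta$,
\begin{equation}\label{ineqk}
(1-q_k^{sp})W'(U(a_k))+\cR_\delta[u_k,\ell_k](x_k)\le C\eps_k\delta^\theta.
\end{equation}

Let $x_0\in H$. Then \eqref{ineqk} applies for large $k$. Dividing by $\eps_k$, we obtain in the limit
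$$b_\infty(a_0)\,\p_n\psi(x_0)+\int_{|y-x_0|>\delta}(g-P)N(x_0,y)\,dy\ge-C\delta^\theta.$$
The terms containing $\nabla\psi(x_0)$ add up to $b_\delta(a_0)\p_n\psi(x_0)=O(\delta^\theta)$. This proves \eqref{far}.

Now let $x_0\in\p H$ and $\p_n\psi(x_0)<0$. Add $\eta x_n$ to $\psi$, with $\eta>0$ so small that the derivative stays negative. Then $g-P\le-\eta y_n+C|y-x_0|^2$ in $H$ near $x_0$. For large $k$ we have $q_k<1$, so $x_k\notin F(u_k)$ by Definition \ref{visc}. Thus \eqref{ineqk} holds, and its first term is nonnegative. It follows that
$$\int_{|y-x_0|>\delta}(g-P)N(x_0,y)\,dy\ge-C\delta^\theta.$$
But $y_nN(x_0,y)$ is homogeneous of degree $-n-\mu$ in $y-x_0$. By Lemma \ref{ker}(a), the left side therefore tends to $-\infty$ as $\delta\to0$. This contradiction proves the last statement of the lemma. That statement implies (ii), because $t^{1-\kappa}\ge t$ on $[0,1]$.
\end{proof}

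\begin{proof}[Proof of Theorem \ref{improve}]
By Theorem \ref{liou}, $f^\pm=P:=c+\xi\cdot x'$ in $H$. We check that this holds on $\p H$ too. By semicontinuity, $f^-\le P\le f^+$ there. Suppose that $f^+(x_0)-P(x_0)>r>0$ at some $x_0\in\p H$. For large $\Lambda$, the maximum of $f^+-P+x_n-\Lambda|x-x_0|^2$ on $\overline B_r(x_0)\cap\overline H$ is then attained in $B_r(x_0)\cap\p H$. This contradicts Lemma \ref{limit}. The same argument applies to $f^-$.

Therefore $\sup_{D_k\cap B_1}|\tilde u_k-P|\to0$. Since $0\in D_k$ and $\tilde u_k(0)=0$, we have $c=0$. By Lemma \ref{order},
$$U(x_n+\eps_k\xi\cdot x'-o(\eps_k))\le u_k\le U(x_n+\eps_k\xi\cdot x'+o(\eps_k))\quad\text{in }B_{1/2}.$$
The vector $(\eps_k\xi,1)$ has length $1+O(\eps_k^2)$. Normalizing it and scaling back, we get \eqref{scales} with $j=k+1$ for large $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
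We first bound the tail. By \eqref{flat}, for some $|c|\le\bar\eps$ the function $U(x_n-|x-e_n/2|^2+c)$ lies below $u$ in $B_{1/4}(e_n/2)$ and touches it at a point $\bar x\in B_{1/8}(e_n/2)$. Then \eqref{key} gives $\cR_{1/8}[u,\ell](\bar x)\ge-C$. Since $u\ge0$, this implies a universal bound for $\|u\|_*$.

Let $x_0\in F(u)\cap B_{3/4}$. If $8\bar\eps\le2^{-k_0(1+\alpha)}$, then $4^\beta u(x_0+x/4)$ satisfies \eqref{scales} with $\nu_j=e_n$ for $j\le k_0$. By Theorem \ref{improve} it satisfies \eqref{scales} for all $j$. The $\nu_j$ converge to a unit vector $\nu(x_0)$, and for $|x|<1/4$ we have
$$U\big(x\cdot\nu(x_0)-C|x|^{1+\alpha}\big)\le u(x_0+x)\le U\big(x\cdot\nu(x_0)+C|x|^{1+\alpha}\big).$$
Also $|\nu(x_0)-e_n|\le C2^{-k_0\alpha}$, which is small if we enlarge $k_0$. Comparing these inequalities at two points shows that $\nu$ is $C^\alpha$ on $F(u)\cap B_{3/4}$. Together with \eqref{flat}, they show that each vertical line through $B_{1/2}$ meets $F(u)$ exactly once, and that $\nu$ is the normal of the resulting graph.
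\end{proof}

\section{The regularity of the linearized problem}

The proof of Theorem \ref{liou} uses three lemmas. They allow us to add subsolutions, to estimate tangential differences, and to classify solutions of one variable.

\begin{lem}\label{sum}
If $(f_1,g_1)$ and $(f_2,g_2)$ are subsolutions, then so is $(f_1+f_2,g_1+g_2)$.
\end{lem}
\begin{proof}
\textbf{Step 1.} We show that (i) is additive, by doubling variables as in \cite{BI}. Let $\psi$ touch $f_1+f_2$ strictly from above at $x_0\in H$. Let $(x,y)$ maximize
$$f_1(x)+f_2(y)-\psi(x)-|x-y|^2/\tau$$
near $(x_0,x_0)$. As $\tau\to0$ we have $x,y\to x_0$, $|x-y|^2/\tau\to0$ and $f_1(x)+f_2(y)\to(f_1+f_2)(x_0)$. Rescale the two inequalities (i) and add them:
$$\PV\int\big[g_1(x+x_nz)+g_2(y+y_nz)-f_1(x)-f_2(y)\big]N(e_n,e_n+z)\,dz\ge0.$$
For a.e.\ small $z$ the bracket is at most $T(z)-T(0)$, where
$$T(z)=\psi(x+x_nz)+|x-y+(x_n-y_n)z|^2/\tau.$$
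The $C^2$ norm of $T$ is bounded independently of $\tau$. So the region $|z|<\delta$ contributes at most $C\delta^\theta$. Letting $\tau\to0$ in the region $|z|>\delta$ gives \eqref{far} for the sum.

\textbf{Step 2.} Let $\kappa<1$ and suppose that (ii) fails for the sum, say at the origin. We reduce to functions of one variable. Since $x_n^2=o(\omega(x_n))$, there are $\psi\in C^2$ and $\eta>0$ such that
$$\Psi=\psi(x')-\eta\,\omega(x_n)-x_n^{1+\alpha}$$
touches $f_1+f_2$ strictly from above at $0$. Let
$$f_2^\tau(x)=\max_{e\in\R^{n-1}}\big(f_2(x+e)-|e|^2/\tau\big),\qquad0<\tau\le1.$$
These functions have a common growth bound and decrease to $f_2$ as $\tau\downarrow0$. By translation invariance, $(f_2^\tau,f_2^\tau)$ satisfies (i). The maximum points $x^\tau$ of $f_1+f_2^\tau-\Psi$ in a fixed small half-ball tend to $0$. If $x^\tau\in H$, then Step 1 and Lemma \ref{ker} give
$$0\le C-m(1+\alpha)(x^\tau_n)^{\alpha-\mu}.$$
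This is false for small $\tau$, so we can fix $\tau$ with $x^\tau\in\p H$.

For $(x',t)$ near $x^\tau$ and all $y'$ we now have
$$f_1(x',t)+f_2(y',t)\le\text{const}+\psi(x')+|x'-y'|^2/\tau-\eta\,\omega(t),$$
with equality at $(x',t)=x^\tau$ for some $y'$. Translate $f_1$ and $f_2$ separately so that both contact points are $0$. By Taylor's formula there are $r_1>0$ and quadratic polynomials $P_i$, with $P_i(0)=f_i(0)$, such that
$$f_1(x',t)-P_1(x')+f_2(y',t)-P_2(y')\le-|x'|^2-|y'|^2-\eta\,\omega(t)$$
for $|x'|,|y'|,t\le r_1$. The functions $G_i(t)=\max_{|x'|\le r_1}(f_i(x',t)-P_i(x'))$ are bounded and upper semicontinuous, and
\begin{equation}\label{G}
G_i(0)=0,\qquad G_1+G_2\le-\eta\,\omega.
\end{equation}

By semicontinuity there is $t_0>0$ such that the maximum is attained in $|x'|\le r_1/2$ whenever $t\le t_0$ and $G_i(t)\ge-t_0$. Suppose that a $C^2$ function touches $G_i$ from above at such a point $t$, with $0<2t\le r\le r_1$. Then
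\begin{equation}\label{oned}
\PV\int_0^r(G_i(t')-G_i(t))N_1(t,t')\,dt'\ge-C(r).
\end{equation}
To see this, apply (i) to $f_i$ at the maximum point $(x',t)$. In the cylinder $\{|y'-x'|<r_1/2,\ y_n<r\}$ use $g_i\le P_i+G_i$. The contributions of $P_i$ and of the exterior of the cylinder are bounded, by symmetry in $y'$ and Lemma \ref{ker}(a).

\textbf{Step 3.} We claim that $a_i=\limsup_{t\downarrow0}G_i/\omega$ lies in $[0,\infty)$. Condition (ii) for $f_i$ gives $a_i\ge0$. If $a_i=\infty$, then for every $\Lambda$ the function $G_i-\Lambda\omega$ has a positive maximum on $[0,r_1]$. It is attained at a point $t>0$ which tends to $0$ as $\Lambda\to\infty$. By \eqref{oned} and $\cL\omega=0$,
$$-C\le-\Lambda\int_{r_1}^\infty(\omega(t')-\omega(t))N_1(t,t')\,dt'\le-c\Lambda.$$
This is impossible for large $\Lambda$.

\textbf{Step 4.} By \eqref{G}, there are an index $i$ and a sequence $\rho\to0$ such that $G_i\le-\eta\omega/2$ on a set $E_\rho\subset(2\rho,3\rho)$ of measure at least $\rho/2$. Given $\sigma\in(0,1)$, choose $r$ so that $G_i\le(a_i+\sigma)\omega$ on $[0,r]$. Put
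$$\zeta(t)=(a_i+\sigma)\omega(t)-2\sigma\omega(t)\chi(t/\rho).$$
By the definition of $a_i$, the function $G_i-\zeta$ has a positive maximum on $[0,r]$, attained at some $t\in(0,\rho)$. Since $\zeta\ge0$ on $E_\rho$,
$$G_i(t')-G_i(t)\le\zeta(t')-\zeta(t)-\tfrac\eta2\,\omega(t')\mathbf 1_{E_\rho}(t')\quad\text{on }[0,r].$$
For small $\rho$ we can apply \eqref{oned}. The function $\cL(\omega\chi)=-\cL(\omega(1-\chi))$ is bounded on $(0,1)$. Hence scaling gives
$$-C(r)\le(C_1\sigma-c_1\eta)\,\rho^{-\kappa-\mu},$$
with $C_1,c_1>0$ universal. Choose $\sigma<c_1\eta/C_1$ and let $\rho\to0$ to reach a contradiction.
\end{proof}

Write $B_R^*=B_R\cap H^*$ and $N^\delta(x,y)=N(x,y)\big(1-\chi((y-x)/\delta)\big)$.

\begin{lem}\label{local}
There is a universal $C$ such that, for every subsolution $(f,g)$ and $0<\delta\le1$,
$$\sup_{B_1^*}f\le C\delta^\theta\sup_{B_4^*}\max\{f,0\}+C\sup_{x\in B_2\cap H}\Big|\int g(y)N^\delta(x,y)\,dy\Big|.$$
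\end{lem}
\begin{proof}
Call the two suprema on the right $M$ and $\Gamma$. Let $\zeta(x)=1-\chi(x/2)$. For $\eta>0$, let $S_\eta$ be the maximum of $f-M\zeta+\eta\omega$ on $\overline B_3\cap H^*$. It is attained at some point $x$, because $\omega(0^+)=-\infty$ when $\kappa\ge1$. If $|x|\ge2$, then $S_\eta\le C\eta$.

Otherwise $x\in H$, by (ii). In $B_\delta(x)\cap H$ we have a.e.
$$g(y)-f(x)\le M(\zeta(y)-\zeta(x))-\eta(\omega(y_n)-\omega(x_n)).$$
Use this in the part of (i) with kernel $N-N^\delta$. Since $|\p_n\zeta(x)|\le Cx_n$ and $\chi$ is an average of indicator functions of balls, Lemma \ref{ker} bounds the term with $\zeta$ by $CM\delta^\theta$. Using $\cL\omega=0$, we get
$$(f(x)+\eta\omega(x_n))\int N^\delta\,dy\le CM\delta^\theta+\int(g+\eta\omega)N^\delta\,dy\le CM\delta^\theta+\Gamma+C(\delta)\eta.$$
Here $\int N^\delta\,dy\ge c$ and $f(x)+\eta\omega(x_n)\ge S_\eta$. So in both cases $S_\eta\le CM\delta^\theta+C\Gamma+C(\delta)\eta$. Let $\eta\to0$.
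\end{proof}

\begin{lem}\label{1d}
A solution $\varphi$ that depends only on $x_n$ is constant.
\end{lem}
\begin{proof}
It suffices to show that $\varphi=c_1+c_2\omega$. Indeed $c_2=0$ then follows from (ii) if $\kappa<1$, and from boundedness near $0$ if $\kappa\ge1$.

Let $G$ be a mollification of $\xi\mapsto\varphi(e^\xi)$. By Lemma \ref{sum} and Riemann sums, $G(\log x_n)$ satisfies (i) from both sides. Since it is smooth, it is annihilated by $\cL$. In the variable $\xi$ this reads $\mathcal AG=0$, where
$$\mathcal AG(\xi)=\PV\int_\R(G(\xi+z)-G(\xi))\,e^zN_1(1,e^z)\,dz,\qquad\mathcal Ae^{\lambda\xi}=m(\lambda)e^{\lambda\xi}.$$
The kernel is $O(e^{\beta z})$ at $-\infty$ and $O(e^{-(1+\mu)z})$ at $+\infty$. The function $G$ and all its derivatives are $O(1+e^{(1+\alpha)\xi})$.

With a smooth cutoff write $G=G_++G_-$, where $G_+$ is supported in $[0,\infty)$ and $G_-$ in $(-\infty,1]$. The function $V=\mathcal AG_+=-\mathcal AG_-$ and its derivatives are $O(e^{(1+\mu)\xi})$ at $-\infty$ and $O(e^{-\beta\xi})$ at $+\infty$. So $\hat V(\lambda)=\int Ve^{-\lambda\xi}\,d\xi$ is holomorphic for $-\beta<\operatorname{Re}\lambda<1+\mu$ and decays rapidly in closed substrips. Moreover,
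$$m\hat G_+=\hat V\ \text{ on }\operatorname{Re}\lambda=1+2\alpha,\qquad m\hat G_-=-\hat V\ \text{ on }\operatorname{Re}\lambda=-2\alpha.$$
By Fourier inversion and Lemma \ref{zeros}, $G(\xi)$ is the sum of the residues of $e^{\lambda\xi}\hat V/m$ between these two lines. The only possible poles are $0$ and $1-\kappa$, so $G$ lies in the span of $1$ and $\omega(e^\xi)$. This span is closed, so it also contains $\varphi(e^\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liou}]
Fix $e\in\R^{n-1}$. By Lemma \ref{sum}, the functions
$$f_e=f^+(\cdot+e)+f^+(\cdot-e)-2f^-,\qquad g_e=g(\cdot+e)+g(\cdot-e)-2g$$
form a subsolution. Let $S(R)=\sup_{B_R^*}\max\{f_e,0\}$. Fix $\delta$ so that $C\delta^\theta\le1/16$ in Lemma \ref{local}, and apply that lemma to $(f_e(R\,\cdot),g_e(R\,\cdot))$ with $R\ge1+|e|$.

For $x\in B_2\cap H$ the kernel $N^\delta$ is smooth in $y'$, and
$$|D^2_{y'}N^\delta(x,y)|\le Cw(x_n,y_n)(1+|y|)^{-n-sp}.$$
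Move the second difference, whose step is $e/R$, from $g(R\,\cdot)$ onto $N^\delta$. The growth bound for $g$ and \eqref{wbound} give
$$S(R)\le\tfrac1{16}S(4R)+C|e|^2R^{\alpha-1}.$$
Since $S(R)=O(R^{1+\alpha})$, iteration yields $S(R)\le C|e|^2R^{\alpha-1}$. As $S$ is nondecreasing, $S\equiv0$. Thus $f_e\le0$ in $H^*$.

For $e=0$ this says that $f^+=f^-=:\varphi$ in $H^*$. Hence $\varphi$ is continuous, equals $g$ a.e., and is a solution. Applying $f_e\le0$ to both $\varphi$ and $-\varphi$ shows that $\varphi=\xi(x_n)\cdot x'+c(x_n)$. Each $\xi_i=\varphi(\cdot+e_i)-\varphi$ is a solution, so it is constant by Lemma \ref{1d}. Then $c=\varphi-\xi\cdot x'$ is a solution, and it is constant too.
\end{proof}

\section{Minimizers}

We use the following known results.
\begin{enumerate}
\item[(R1)] \cite[Section 2]{Co}. A minimizer is continuous in $\Omega$. If $B_{4r}(x)\subset\Omega$, then
$$\sup_{B_r(x)}u\le C\Big(\inf_{B_r(x)}u+r^s\sup_{B_{2r}(x)}W(u)^{1/p}\Big).$$
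\item[(R2)] Let $u\ge0$ in $\R^n$ be a weak solution of $Lu=0$ in $B_2$. Then $\sup_{B_1}u\le C\inf_{B_1}u$ by \cite{DKP}, and by \cite{BLS,GL},
$$\|u\|_{C^s(B_{1/2})}\le C\big(\sup\nolimits_{B_1}u+\|u\|_*^{1/(p-1)}\big).$$
\end{enumerate}

The next proof slides a family of barriers through the minimizer, in the spirit of the nonlocal field theory of \cite{CEF}.

\begin{prop}\label{minvisc}
Minimizers are viscosity solutions.
\end{prop}
\begin{proof}
Suppose that $U(h)$ touches $u$ from below at $x_0$ and that the required inequality fails. Put $h_1=\lambda h-|x-x_0|^2$. Here $\lambda=1$ if $u(x_0)>0$. If $x_0\in F(u)$, we choose $\lambda<1$ with $\lambda|\nabla h(x_0)|>1$.

Let $\ell$ be the tangent affine function of $h_1+t$ at $x$, and write $a=h_1(x)+t$ and $q=|\nabla h_1(x)|$. Let $C_0r^\theta$ be the bound given by Lemma \ref{near}(a) for these functions. We claim that for some small $r,c>0$,
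\begin{equation}\label{strict}
(1-q^{sp})W'(U(a))+\cR_r[u,\ell](x)+C_0r^\theta\le-c
\end{equation}
whenever $(x,t)$ is near $(x_0,0)$ and $a>0$. If $u(x_0)>0$, this follows from Lemma \ref{split} and continuity. If $x_0\in F(u)$, the first term is nonpositive. At $(x_0,0)$ the second tends to $-\infty$ as $r\to0$, by $u\ge U(h)$, Lemma \ref{near}(a) and \eqref{gain}. The claim again follows by continuity.

For $0\le t\le T$, with $T$ small, let $u_t=\max\{u,U(h_1+t)\}$ in $B_{2r}(x_0)$ and $u_t=u$ elsewhere. Then $u_0=u$, $u_T\not\equiv u$, and $u_t=u$ outside $B_{\sqrt T}(x_0)$. At points where $u_t>u$, \eqref{dec} and \eqref{strict} give, for $\rho<r$,
$$L^\rho u_t(x)\le q^{sp}L^{q\rho}U(a)+(q^{sp}-1)W'(U(a))-c.$$

Let $E^\rho$ be the first term of $J$ restricted to $|x-y|>\rho$. Then
$$E^\rho(u_T)-E^\rho(u)=\int\!\!\int_0^TL^\rho u_t\,\p_tu_t\,dt\,dx.$$
For fixed $x$, the slope $q$ does not depend on $t$. Where $u_t(x)>u(x)$ we have $\p_tu_t=U'(a)$, and $a$ runs from $U^{-1}(u(x))$ to $U^{-1}(u_T(x))$. Let $\rho\to0$, using \eqref{hamid} and bounded convergence. We obtain
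$$J(u_T)-J(u)\le\int(1-q^{sp})\Big[W(u_T)-W(u)-\int_u^{u_T}W'(\tau)\,d\tau\Big]dx-c\int(u_T-u)\,dx.$$
The bracket vanishes unless $\gamma=0$ and $u(x)=0<u_T(x)$. In that case it equals $1$, and $q>1$. Thus $J(u_T)<J(u)$, a contradiction.

For contact from above, take $h_1=\lambda h+|x-x_0|^2$ and $u_t=\min\{u,U(h_1-t)\}$. If $x_0\in F(u)$, choose $\lambda>1$ with $\lambda|\nabla h(x_0)|<1$. The pointwise inequalities and the sign of $\p_tu_t$ are both reversed. Also $u_T\not\equiv u$, because $x_0$ lies in the closure of $\Omega^+(u)$. So again $J(u_T)<J(u)$.
\end{proof}

The following nondegeneracy lemma adapts an argument of \cite{AC}.

\begin{lem}\label{nondeg}
Let $u$ be a minimizer in $B_2$, with $\sup_{B_1}u+\|u\|_*\le M$. For $1/2\le r<R\le1$,
\begin{equation}\label{cacc}
Y(r):=[u]^p_{W^{s,p}(B_r)}+\int_{B_r}W(u)\le\frac{C(M)}{(R-r)^{n+p}}\int_{B_R}u.
\end{equation}
Moreover, there is $\sigma(M)>0$ such that $u\le\sigma$ in $B_1$ implies $u=0$ in $B_{1/2}$.
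\end{lem}
\begin{proof}
Let $\zeta$ be a cutoff between $B_r$ and $B_{(r+R)/2}$, and let $v=(1-\zeta^p)u$. If $\zeta(x)\ge\zeta(y)$, convexity gives
$$|v(x)-v(y)|^p\le(1-\zeta(x)^p)|u(x)-u(y)|^p+p^pu(y)^p|\zeta(x)-\zeta(y)|^p.$$
We use this on $B_R\times B_R$. For $x\in\operatorname{supp}\zeta$ and $y\notin B_R$ we use
$$|v(x)-u(y)|^p\le|u(x)-u(y)|^p+p\,u(y)^{p-1}u(x).$$
Since $W(v)\le W(u)$ and $v=0$ in $B_r$, the inequality $J(u)\le J(v)$ yields \eqref{cacc}.

If $u\le1$ in $B_1$, then $u^p\le W(u)$ there. By the Sobolev inequality, $\|u\|_{L^{\bar p}(B_r)}^p\le CY(r)$ for some $\bar p>p$. Write $1=(1-\vartheta)\gamma+\vartheta\bar p$. H\"older's inequality gives
$$\int_{B_r}u\le CY(r)^{1-\vartheta+\vartheta\bar p/p}.$$
The exponent exceeds $1$. Combined with \eqref{cacc}, De Giorgi's iteration shows that $\int_{B_{1/2}}u=0$ if $\int_{B_1}u$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mini}(a)]
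Let $x_0\in F(u)$ and $S(r)=r^{-\beta}\sup_{B_r(x_0)}u$. By (R1), $S(r)\le CS(2r)^{\gamma/p}$, so $S$ is bounded for small $r$. Hence $u_r(x)=r^{-\beta}u(x_0+rx)$ satisfies
\begin{equation}\label{tight}
\int_{|y|>R}u_r^{p-1}K\le C(R^{-\mu}+r^\mu),\qquad R\ge1.
\end{equation}
With Lemma \ref{nondeg} we conclude that
\begin{equation}\label{growth}
cr^\beta\le\sup_{B_r(x_0)}u\le Cr^\beta\quad\text{for small }r,
\end{equation}
locally uniformly in $x_0\in F(u)$.

A locally uniform limit $v$ of functions $u_{r_k}$, with $r_k\to0$, is called a \emph{blow-up}. By \eqref{tight}, $\|u_{r_k}-v\|_*\to0$. Lemma \ref{nondeg}, applied on small balls, shows that
\begin{equation}\label{vanish}
u_{r_k}=0\text{ on any compact subset of }\operatorname{int}\{v=0\},\text{ for large }k.
\end{equation}
If $v=U(x_n)$, it follows that $u_{r_k}$ satisfies \eqref{flat} for large $k$. Now apply Proposition \ref{minvisc} and Theorem \ref{main}.
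\end{proof}

From now on $\gamma=0$. Then $u$ is a weak solution of $Lu=0$ in $\Omega^+(u)$. For $x\in\Omega^+(u)$ near $F(u)$, let $d(x)=\operatorname{dist}(x,F(u))$. Apply (R2) and Lemma \ref{nondeg} at scale $d(x)/2$, using \eqref{tight} and \eqref{growth} at the nearest free boundary point. This gives
\begin{equation}\label{Cs}
u\in C^s_{\rm loc}(\Omega),\qquad u\ge c\,d^s\ \text{ in }\Omega^+(u),\text{ locally near }F(u).
\end{equation}
So blow-ups exist along subsequences. Each blow-up $v$ has $[v]_{C^s(\R^n)}<\infty$ and $\sup_{B_r}v\ge cr^s$. Passing to the limit in Lemma \ref{split}, we see that $v$ satisfies the inequalities of Definition \ref{visc} at points where $v>0$. By a diagonal argument, blow-ups of $v$ at $0$ are again blow-ups of $u$ at $x_0$.

\begin{lem}\label{half}
Let $\gamma=0$ and let $v$ be a blow-up at $x_0$. Suppose that either $v=0$ in $\{x_n\le0\}$, or $v\ge cU(x_n)$ for some $c>0$. Then $x_0$ is regular.
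\end{lem}
\begin{proof}
In the first case let $a=\limsup U^{-1}(v(x))/x_n$, as $x\to0$ in $H$. The bounds above give $0<a<\infty$. Let $v_k\to v_0$ be a blow-up sequence of $v$ at $0$. Then $v_k\le U(a_kx_n)$ in $B_2$, with $a_k\to a$, and $v_0\le U(ax_n)$ in $\R^n$. We claim that $v_0=U(ax_n)$.

Let $h=(a_k-\sigma\chi)x_n$, with $\sigma>0$ small. For large $k$, the definition of $a$ shows that $M_k=\max_{\overline B_2}(v_k-U(h))$ is positive. It is attained at some $x\in B_1\cap H$. The function $U(h)+M_k$ is smooth near $x$ with nonzero gradient, so $Lv_k(x)\le0$. Let $\ell$ be the tangent of $h$ at $x$. Lemma \ref{split} for $v_k-M_k$ gives, for small $r$,
$$\cR_r[v_k,\ell](x)\le\cR_r[v_k-M_k,\ell](x)\le Cr^\theta.$$
Let $k\to\infty$ and then $\sigma\to0$. We find $\bar x\in\overline B_1\cap\overline H$ with $\cR_r[v_0,ay_n](\bar x)\le Cr^\theta$ for all small $r$. The integrand is nonnegative, so it vanishes. This proves the claim.

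In the second case, use the $\liminf$, the function $h=(a_k+\sigma\chi)x_n$ and the maximum of $U(h)-v_k$. The same argument gives $v_0=U(ax_n)$ with $0<a<\infty$.

Thus $u_{r_k}\to U(ax_n)$ along some sequence, and it remains to show that $a=1$. Suppose that $1<a'<a$, and let $h=a'x_n-|x|^2$. Minimize $U^{-1}(u_{r_k})-h$ over the closure of $\{u_{r_k}>0\}$ in a small cylinder. By \eqref{vanish} and Lemma \ref{order}, $U(h+c_k)$ touches $u_{r_k}$ from below at $x_k$, where $c_k\to0$ and $x_k\to0$. Since $|\nabla h(x_k)|>1$, we have $u_{r_k}(x_k)>0$. In the limit, \eqref{key} and \eqref{gain} give
$$0\le\cR_r[U(ay_n),a'y_n](0)+Cr^\theta=-cr^{-s}+Cr^\theta,$$
which is false for small $r$. If $a<a'<1$, argue from above with $a'x_n+|x|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mini}(b)]
At a point with an exterior ball or a measure-theoretic normal, blow-ups vanish in a half-space. At a point with an interior ball, \eqref{Cs} gives $v\ge cU(x_n)$ after a rotation. So Lemma \ref{half} applies. Points with an interior ball are dense in $F(u)$. By part (a), all free boundary points near a regular point have a normal, so the regular set is open.
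\end{proof}

\begin{proof}[Proof of Theorem \ref{mini}(c)]
We use the translation method of Savin and Valdinoci \cite{SV}. Let $u_k\to v$ be a blow-up sequence and fix $e\in\R^2$. For large $R=2^l$ let
$$\zeta(x)=\min\{1,(2-\log|x|/\log R)_+\},\qquad u_k^\pm(x\pm\zeta(x)e)=u_k(x).$$
Take $k$ large and let $J$ be the energy in $B_{2R^2}$. Change variables in $J(u_k^\pm)$. The Jacobians are $1\pm\p_e\zeta$, so the potential terms cancel and
$$J(u_k^+)+J(u_k^-)-2J(u_k)=\frac1{2p}\iint|u_k(x)-u_k(y)|^p\big(\Xi(1)+\Xi(-1)-2\Xi(0)\big)\,dx\,dy,$$
where
$$\Xi(t)=K\big(x-y+t(\zeta(x)-\zeta(y))e\big)(1+t\p_e\zeta(x))(1+t\p_e\zeta(y)).$$

Let $A_l=B_R$ and $A_j=B_{2^j}\setminus B_{2^{j-1}}$ for $j>l$. For $x\in A_i$ and $y\in A_j$ with $i\le j$,
$$|\nabla\zeta(x)|\le\frac{C}{l\,2^i},\qquad|\nabla\zeta(y)|+\frac{|\zeta(x)-\zeta(y)|}{|x-y|}\le\frac{C(1+j-i)}{l\,2^j}.$$
Hence $|\Xi''|\le Cl^{-2}(1+j-i)2^{-i-j}K(x-y)$ on $[-1,1]$, and $\Xi''=0$ if $i>2l$. For $i\le2l$ we also have
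$$\iint_{A_i\times A_j}|u_k(x)-u_k(y)|^pK(x-y)\le C4^i.$$
For $j\le i+1$ this is \eqref{cacc} rescaled. For $j\ge i+2$ it follows from \eqref{growth} and the bound $\int_{A_j}u_k^pK\le C$. That bound is scale invariant, and it holds by \eqref{growth} and the finiteness of the energy of $u$. Summing over $i,j$ and using $J(u_k^-)\ge J(u_k)$, we get $J(u_k^+)-J(u_k)\le C/l$.

The functions $\max\{u_k,u_k^+\}$ and $\min\{u_k,u_k^+\}$ are competitors. The sum of their energies is $J(u_k)+J(u_k^+)-\mathcal D$, where
$$\mathcal D=\int_{\{u_k>u_k^+\}}\int_{\{u_k<u_k^+\}}K(x-y)\int_{u_k^+(x)}^{u_k(x)}\int_{u_k(y)}^{u_k^+(y)}\Phi'(t-t')\,dt'\,dt\,dy\,dx.$$
Thus $\mathcal D\le C/l$. In $B_{R/2}$ we have $u_k^+=u_k(\cdot-e)$. Let $k\to\infty$ and then $l\to\infty$. By Fatou's lemma, $v-v(\cdot-e)$ does not change sign.

The set $\mathcal C=\{e:v(\cdot+e)\ge v\}$ is closed and stable under addition, and $\mathcal C\cup-\mathcal C=\R^2$. If $e\in\mathcal C$, then $e/2\in\mathcal C$, since otherwise $-e/2\in\mathcal C$ and $e/2=e-e/2\in\mathcal C$. So $\mathcal C$ is a closed convex cone, and it contains a closed half-plane. Since $v(0)=0$, the function $v$ vanishes on $-\mathcal C$. Lemma \ref{half} concludes the proof.
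\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{zeros}]
Write $2\lambda-1+\kappa=b+i\tau$ and $\varrho(\xi)=(\sinh\beta\xi)^{p-2}(\sinh\xi)^{-1-sp}$. Up to a positive factor,
\begin{align*}
\operatorname{Re}m&=\int_0^\infty\big[\cosh(b\xi)\cos(\tau\xi)-\cosh((1-\kappa)\xi)\big]\varrho\,d\xi,\\
\operatorname{Im}m&=\int_0^\infty\sinh(b\xi)\sin(\tau\xi)\,\varrho\,d\xi.
\end{align*}
In the first integral, the part over $(0,\delta)$ is at most $C\delta^{p-sp}$. By the Riemann--Lebesgue lemma, the rest tends to $-\int_\delta^\infty\cosh((1-\kappa)\xi)\varrho$ as $|\tau|\to\infty$. Both statements are uniform in closed substrips of $-\beta<\operatorname{Re}\lambda<1+\mu$. So in such a substrip $\operatorname{Re}m\le-c$ for large $|\tau|$, and $m$ has finitely many zeros. It therefore suffices to exclude zeros with $\tau\ne0$ and $0\le\operatorname{Re}\lambda\le1$, that is, with $\kappa-1\le b\le1+\kappa$.

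If $|b|\le|1-\kappa|$, then $\operatorname{Re}m<0$. This settles the case $\gamma=0$.

Let $|1-\kappa|<b\le1+\kappa$. We show that $\sinh(b\xi)\varrho(\xi)$ is strictly decreasing. Then $\operatorname{Im}m$ is an alternating series with strictly decreasing terms, so it is not zero. Let $\Theta(\xi)=\xi\coth\xi$, and note that $\Theta$ is increasing and $\Theta(\xi)/\xi$ is strictly decreasing. Taking the logarithmic derivative, it suffices to prove that
$$\Sigma:=\Theta((1+\kappa)\xi)+(p-2)\Theta(\beta\xi)-(1+sp)\Theta(\xi)<0.$$

Suppose that $\beta\ge1$. Since $\Theta$ is subadditive and $\kappa<\beta$, we have $\Theta((1+\kappa)\xi)\le\Theta(\xi)+\Theta(\beta\xi)$. Hence
$$\Sigma\le(p-1)\Theta(\beta\xi)-sp\,\Theta(\xi)\le-\mu\,\Theta(\xi)<0.$$

Suppose that $\beta<1$. Then $\kappa<1$, $\Theta((1+\kappa)\xi)<(1+\kappa)\Theta(\xi)$ and $\beta\Theta(\xi)\le\Theta(\beta\xi)\le\Theta(\xi)$. If $p\le2$, then
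$$\Sigma<(\kappa+(p-2)\beta-sp)\Theta(\xi)=-2\mu\,\Theta(\xi)<0.$$
If $p>2$, then $\Sigma<(\kappa+p(1-s)-2)\Theta(\xi)\le0$ by \eqref{range}.
\end{proof}

\end{document}
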